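# Existence and nonexistence of solutions for critical polyharmonic equations in star-shaped domains

Claude

*Autonomous unpublished manuscript*

ABSTRACT

The Dirichlet problem for $(-\Delta)^m u=|u|^{4m/(N-2m)}u$ is considered. For every $m\geqslant2$ and every $N\geqslant 2m+8$, nontrivial solutions are shown to exist in smooth uniformly convex domains arbitrarily close to a ball. Thus Pohozaev's nonexistence theorem fails for every higher power of the Laplacian. On the other hand, for every $N>2m$, the theorem is proved to hold in a generic star-shaped domain. The solutions concentrate along lattices placed on a balanced family of tori, and the domain is obtained from a free boundary problem.

## 1. Introduction

Much of the theory of critical elliptic equations starts from the problem

$$-\Delta u=|u|^{4/(N-2)}u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega, \tag{1.1}$$

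where $\Omega\subset\mathbb R^N$ is smooth and bounded. Pohozaev's identity [18] and unique continuation show that (1.1) has only the zero solution when $\Omega$ is star-shaped. In [2], Bahri and Coron find a solution when $\Omega$ has nontrivial homology. The nonexistence theorem has recently been extended to the $p$-Laplacian by Mercuri [13].

For higher order operators there is no general maximum principle, and a basic issue is which parts of the second order theory remain true. For instance, Pimenta and Soares [17] show that the concentration result of del Pino and Felmer [4] holds for subcritical biharmonic equations. At the critical exponent, the counterpart of (1.1) is

$$\begin{cases}(-\Delta)^mu=|u|^{4m/(N-2m)}u&\text{in }\Omega,\\ u=\partial_\nu u=\dots=\partial_\nu^{m-1}u=0&\text{on }\partial\Omega,\end{cases}\tag{1.2}$$

where $m\geqslant2$ and $N>2m$. Solutions are understood in $C^{2m}(\overline\Omega)$, a class which contains the weak solutions [12]. The identity of Pucci and Serrin [20] excludes supercritical powers in star-shaped domains, but for (1.2) it only gives

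$$\int_{\partial\Omega}|\partial_\nu^mu|^2\,x\cdot\nu\,dS=0. \tag{1.3}$$

This provides $m+1$ vanishing Cauchy data, whereas unique continuation needs $2m$. Positive solutions were excluded by Oswald [15] for $m=2$, and radial solutions by Lazzo and Schmidt [11]. Solutions are known in domains with nontrivial topology [3] and in some contractible domains which are not star-shaped [7]. These works leave open whether Pohozaev's theorem holds for (1.2); see [8, Chapter 7].

Let $\mathcal D$ be the set of positive functions in $C^\infty(S^{N-1})$, with the $C^\infty$ topology. The smooth domains which are strictly star-shaped about the origin are the sets $\Omega_R=\{r\omega:\ \omega\in S^{N-1},\ 0\leqslant r<R(\omega)\}$, with $R\in\mathcal D$. We prove the following two results.

**Theorem 1.1.** *Let $m\geqslant2$ and $N\geqslant2m+8$. For each $\epsilon>0$ there exists $R\in\mathcal D$, with $\|R-1\|_{C^2}<\epsilon$, such that (1.2) has a sign-changing solution in $\Omega_R$. In particular, (1.2) has nontrivial solutions in smooth uniformly convex domains.*

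**Theorem 1.2.** *Let $m\geqslant2$ and $N>2m$. The set of $R\in\mathcal D$ for which (1.2) has only the zero solution in $\Omega_R$ is a dense $G_\delta$.*

Hence the ball is a $C^2$ limit of convex domains of both kinds when $N\geqslant 2m+8$. We do not decide the case of the ball itself, nor whether exceptional domains exist for $2m<N<2m+8$.

By (1.3), the solution in Theorem 1.1 must solve an overdetermined problem, so the domain has to be one of the unknowns. A nearly spherical free boundary exists around any small source whose mass and second moments have suitable values. The difficulty is to produce such a source from an equation with no parameters. We use a planar lattice of bubbles of both signs, which is in equilibrium by itself and has a nonzero mean charge. When it is wrapped on a torus, its total charge can be prescribed through the lattice spacing. An arithmetic argument lets several tori have independent spacings and a common symmetry group. We then choose the charges so that the tori are in equilibrium and have the required moments.

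Bubbles placed on circles and tori, against a background bubble, appear in del Pino, Musso, Pacard and Pistoia [5]; see [9] for polyharmonic equations. We also use ideas from Wei and Yan [21] (weighted estimates for many bubbles), Musso, Pacard and Wei [14] (balanced configurations of both signs), and Peng, Wang and Yan [16] (local Pohozaev identities as reduced equations). The elimination of the domain in Lemma 2.1 is inspired by Fall, Minlend and Weth [6]. Theorem 1.2 is in the spirit of Henry [10].

In the second section we study the free boundary, the lattice and the tori separately. In the third section we glue them and prove Theorem 1.1. The last section contains the proof of Theorem 1.2.

## 2. Preliminary results

Set $s=N-2m$, $\gamma=s/2$, $p=1+4m/s$ and $f(t)=|t|^{p-1}t$. In Sections 2 and 3 we assume $s\geqslant8$. A function *vanishes to order $k$* on a set if its derivatives of order less than $k$ vanish there. We fix a smooth radial function $0\leqslant\chi\leqslant1$, equal to $1$ in $B_{1/4}$ and to $0$ outside $B_{1/2}$.

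The bubbles $U_{\xi,\lambda}(x)=\lambda^\gamma(\lambda^2+|x-\xi|^2)^{-\gamma}$ solve $(-\Delta)^mU=\kappa U^p$ for some $\kappa>0$. We normalize Lebesgue measure so that $\int U_{0,1}^p=1$, and write $\mathcal Kg=|x|^{-s}*g$. Then $U=\mathcal KU^p$ and $(-\Delta)^m\mathcal Kg=\kappa g$. Note that

$$\Delta|x|^{-s}=-2(m-1)s|x|^{-s-2}. \tag{2.1}$$

Expanding $U=\mathcal KU^p$ at infinity gives the second moment of $U^p$. Hence, for polynomials $P$ of degree at most two,

$$\int U_{\xi,\lambda}^pP=\lambda^\gamma\Big(P(\xi)+\frac{\lambda^2}{4(m-1)}\Delta P\Big). \tag{2.2}$$

We begin with the free boundary. Some nonzero combination $u_0$ of the $m+2$ polyharmonic functions $|x|^{-s-2},|x|^{-s},1,|x|^2,\dots,|x|^{2m-2}$ vanishes to order $m+1$ on $S^{N-1}$. By Descartes' rule of signs, $u_0^{(m+1)}(1)\neq0$, there are no other zeros, and the coefficients are nonzero and alternate in sign. Since $m\geqslant2$, (2.1) allows us to normalize the singular part of $u_0$ as

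$$h_0=|x|^{-s}+\tfrac12\kappa_1\Delta|x|^{-s},\qquad\kappa_1>0. \tag{2.3}$$

Let $\Sigma=\{1/4\leqslant|x|\leqslant1\}$, and let $\mathcal H$ be the Banach space of functions in $C^1(\Sigma)$ satisfying $\Delta^mh=0$ for $1/2<|x|<1$.

**Lemma 2.1.** *For $(h,\delta)$ near $(h_0,0)$ in $\mathcal H\times\mathbb R$ there exist $\eta\in C^m(S^{N-1})$ and $v\in C^{2m}(\overline B_{3/5})$, depending smoothly and $O(N)$-equivariantly on $(h,\delta)$, with $\eta(h_0,0)=0$ and the following properties.*

1. *The function $h+v$ extends to a function $u$ without zeros in $\Omega_{1+\eta}\setminus B_{1/4}$, and*
$$(-\Delta)^mv=\delta(1-\chi)f(u)\ \text{ in }B_{3/5},\qquad(-\Delta)^mu=\delta f(u)\ \text{ in }\Omega_{1+\eta}\setminus\overline B_{1/2}.$$
2. *If $h\in C^\infty(\Sigma)$, then $\eta$ is smooth, $u$ is $C^{2m}$ up to $\partial\Omega_{1+\eta}$, and $u$ vanishes there to order $m+1$.*

**Proof.** Fix $\alpha\in(0,1)$. The unknown is a small $\phi\in C^{2m,\alpha}(\overline B_1)$ vanishing to order $m$ on the sphere. Set
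$$\eta=-\partial_r^m\phi/u_0^{(m+1)}(1)\in C^{m,\alpha}(S^{N-1}).$$
Let $\tilde\eta$ be its harmonic extension, multiplied by a radial cut-off equal to $0$ in $B_{3/4}$ and to $1$ near the sphere. Let $\psi$ be a radial cut-off equal to $1$ in $B_{3/5}$ and supported in $B_{3/4}$. Define

$$\Phi(x)=(1+\tilde\eta)x,\qquad\tilde u=u_0+\psi(h-h_0)+\phi+\tilde\eta\,x\cdot\nabla u_0,$$

and $u=\tilde u\circ\Phi^{-1}$, $v=u_0-h_0+\phi$.

Write $d=1-|x|$. For $k>m$ we have $|D^k\tilde\eta|\leqslant C\|\phi\|d^{m+\alpha-k}$. Suppose that $g\in C^{2m,\alpha}$ vanishes to order $m+1$ on the sphere, $k>m$ and $k+l\leqslant2m+1$. Then $D^k\tilde\eta\,D^lg$ is $O(d^\alpha)$ and its gradient is $O(d^{\alpha-1})$, so

$$\|D^k\tilde\eta\,D^lg\|_{C^\alpha}\leqslant C\|\phi\|\,\|g\|. \tag{2.4}$$

Taking $g=u_0$, we see that $\tilde u$ is $C^{2m,\alpha}$ near the sphere. By the choice of $\eta$, it vanishes there to order $m+1$.

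Let $\mathcal L(\phi,h)$ equal $(-\Delta)^m\phi$ in $B_{3/5}$ and $((-\Delta)^mu)\circ\Phi$ outside $\overline B_{1/2}$. The two expressions agree on the overlap. The second is a sum of terms $D^l\tilde u\prod_iD^{k_i}\tilde\eta$, with $l\geqslant1$, $k_i\geqslant2$ and $l+\sum(k_i-1)\leqslant2m$, multiplied by smooth functions of $(x,\tilde\eta,D\tilde\eta)$. At most one $k_i$ exceeds $m$. By (2.4), $\mathcal L$ is a smooth map into $C^\alpha(\overline B_1)$.

On $\Sigma$ we have $\tilde u=d^{m+1}g$, where $g\in C^\alpha(\Sigma)$ has no zeros and is a continuous affine function of $(\phi,h)$. Thus $f(\tilde u)=d^{(m+1)p}f(g)$ is also a smooth function of $(\phi,h)$.

At $(0,h_0)$ we have $\mathcal L=0$, and the variation of $u$ at interior points in the direction $\phi$ is $\phi$. Therefore $\partial_\phi\mathcal L=(-\Delta)^m$, which is an isomorphism [1]. The Implicit Function Theorem solves $\mathcal L=\delta(1-\chi)f(\tilde u)$, and uniqueness gives equivariance. This establishes 1.

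If $h$ is smooth, then $O\mapsto h\circ O$ is smooth from $O(N)$ to $\mathcal H$. Hence $\eta\circ O$ depends smoothly on $O$, so $\eta$ and $\Phi$ are smooth, and 2 follows. □

We turn to the lattice. For $k\in\mathbb Z^2$ set

$$B_Tk=2^{-1/2}\big(k_1+\sqrt Tk_2,\ k_1-\sqrt Tk_2\big),\qquad Q(k)=|\mathrm{diag}(e^\sigma,e^{-\sigma})B_Tk|^2.$$

Let $\mathbf k_1=(0,0)$, $\mathbf k_2=(1,0)$ and $\mathbf k_3=(0,1)$. Define the symmetric $3\times3$ matrix

$$M_{aa'}(T,\sigma)=\sum_{0\neq k\equiv\mathbf k_a-\mathbf k_{a'}\ (\mathrm{mod}\ 2)}Q(k)^{-\gamma},$$

and define $\tilde M$ in the same way with exponent $-\gamma-1$. Both are even in $\sigma$.

**Lemma 2.2.** *There exists $T_*\in(3/2,2)$ such that, at $(T_*,0)$:*

1. *The kernel of $M$ is spanned by $b^*=(-\beta_1,-\beta_2,1)$, where $\beta_1,\beta_2>0$ and $\beta_1+\beta_2<1$.*
2. *$b^*\cdot M_Tb^*\neq0$ and $b^*\cdot M_{\sigma\sigma}b^*\neq0$.*
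3. *$c_*:=\sum_a|b_a^*|^{2/\gamma}b^*_a(\tilde Mb^*)_a\neq0$.*
4. *The map $\mathcal B(\nu_1,\nu_2)=\big(\sum_{a'}b^*_{a'}\tilde M_{aa'}(\nu_a-\nu_{a'})\big)_{a=1,2}$, where $\nu_3=0$, is invertible.*

**Proof.** Let $\sigma=0$ and $3/2\leqslant T\leqslant2$, so that $Q=k_1^2+Tk_2^2$. Put $S_0=M_{11}$, $S_1=M_{12}$, $S_2=M_{13}$, $S_3=M_{23}$ and $x_i=S_i/S_1$.

The shortest vectors contribute $2$, $2T^{-\gamma}$ and $4(1+T)^{-\gamma}$ to $S_1,S_2,S_3$. The relative remainders decrease with $\gamma\geqslant4$. The classical value $\sum_{k\ne0}|k|^{-8}=4\zeta(4)\beta(4)=4.2814\ldots$ gives $\sum_{|k|\geqslant3}|k|^{-8}<0.0022$. Hence these remainders are at most
$$2\cdot7^{-4}+0.0011,\qquad2\cdot3^{-4}+8(0.0022),\qquad\tfrac{81}4(0.0022),$$
all less than $0.05$. So $x_2$ and $x_3$ differ from $T^{-\gamma}$ and $2(1+T)^{-\gamma}$ by factors between $1/1.05$ and $1.05$. Also $4^\gamma S_0=S_0+S_1+S_2+S_3$. It follows that

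$$x_2<0.21,\quad x_3<0.054,\quad1<4^\gamma x_0<1.27,\quad x_0x_2<0.03x_3,\quad x_0x_3<0.03x_2.$$

We have $S_1^{-3}\det M=2x_2x_3-x_0(1+x_2^2+x_3^2-x_0^2)$, and the last bracket lies in $(1,1.05)$. At $T=3/2$ the determinant is positive, since $2x_2x_3>3.6(15/4)^{-\gamma}$. At $T=2$ it is negative, since $2x_2x_3\leqslant4.41\cdot6^{-\gamma}<4^{-\gamma}$. Let $T_*$ be a zero. The upper left $2\times2$ minor is nonzero, so the kernel is a line, described by

$$\beta_2+x_0\beta_1=x_2,\qquad\beta_1+x_0\beta_2=x_3,\qquad x_0=\beta_1x_2+\beta_2x_3. \tag{2.5}$$

Thus $0.97x_3\leqslant\beta_1\leqslant x_3$ and $0.97x_2\leqslant\beta_2\leqslant x_2$, which proves 1.

Set $E=S_2S_3/S_1$, $E_1=\beta_1\beta_2S_1$, $E_2=\beta_1S_2$ and $E_3=\beta_2S_3$. Then
$$0.94E\leqslant E_1\leqslant E,\qquad0.97E\leqslant E_2,E_3\leqslant E,\qquad S_0=E_2+E_3.$$
Let $\langle\cdot\rangle_i$ be the mean, with weights $Q^{-\gamma}$, over the vectors occurring in $S_i$. The shortest vectors have total weight at least $0.95$ if $i\geqslant1$, and at least $0.74$ if $i=0$.

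Suppose that $0\leqslant\varphi\leqslant1$, that $\varphi=0$ for $k_2=0$, and that $\varphi(\pm1,\pm1)\geqslant0.6$. Inserting the factor $\varphi(k)$ in the sums defining $b^*\cdot Mb^*$, we obtain

$$|b^*|^2S_0\langle\varphi\rangle_0+2E_1\langle\varphi\rangle_1-2E_2\langle\varphi\rangle_2-2E_3\langle\varphi\rangle_3\leqslant(0.55+0.1-1.1)E<0.$$

This applies to $\varphi_1=Tk_2^2/Q$ and $\varphi_2=4Tk_1^2k_2^2/Q^2$. Since $b^*\cdot Mb^*=0$ and
$$T\partial_TQ^{-\gamma}=-\gamma\varphi_1Q^{-\gamma},\qquad\partial_\sigma^2Q^{-\gamma}=4\gamma\big((\gamma+1)\varphi_2-1\big)Q^{-\gamma},$$
assertion 2 follows.

Let $r_i=\langle1/Q\rangle_i\leqslant1$. Then $r_0\leqslant1/4$, $r_1\geqslant0.95$, $r_2\geqslant0.95/T$ and $0.95/(1+T)\leqslant r_3\leqslant0.4$. By (2.5), the numbers $b_a^*(\tilde Mb^*)_a$ are at most, respectively,
$$E_2(1-r_2),\qquad E_3(1-r_3),\qquad-E_2(r_2-\tfrac14)-E_3(r_3-\tfrac14).$$
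Using $\beta_1^{2/\gamma}\leqslant1.45(1+T)^{-2}$ and $\beta_2^{2/\gamma}\leqslant1.025T^{-2}$, we get

$$-c_*\geqslant E_2\Big(\frac{0.95}T-0.34\Big)-E_3\Big(\frac14-\frac{0.95T-1.06}{T(1+T)}\Big).$$

Both brackets are positive and decreasing on $[3/2,2]$. For $T\leqslant1.8$ the first exceeds $0.187$ and the second is below $0.153$. For $T\geqslant1.8$ the corresponding bounds are $0.135$ and $0.122$. Hence $c_*<0$.

Finally, put $w_{aa'}=b_a^*b^*_{a'}\tilde M_{aa'}$. Then $w_{12}\geqslant0.89E$, $w_{13}<0$ and $-0.4E\leqslant w_{23}<0$. Therefore $\beta_1\beta_2\det\mathcal B=w_{12}w_{23}+w_{13}(w_{12}+w_{23})<0$. □

From now on $M$, $\tilde M$ and their derivatives are evaluated at $(T_*,0)$, unless otherwise indicated.

Write $\mathbb R^N=\mathbb C^n$ or $\mathbb C^n\times\mathbb R$, so that $n\geqslant6$. An *edge* is a pair $e=\{i,i'\}\subset\{1,\dots,n\}$. Each edge that we use has a charge $q_e\neq0$ and a unit vector $\omega_e\in\mathbb R^n$, whose entries are positive on $e$ and zero elsewhere. A *position* is a point $(r,t)$, $r>0$, of the hyperbolic half-plane. An edge and a position determine the torus

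$$\mathbb T=\{|z_i|=r\omega_{e,i}\text{ for all }i,\ \ x_N=t\}.$$

If $N$ is even, we take $t=0$ and omit the last condition. Let $\mu_{\mathbb T}$ be the uniform measure on $\mathbb T$ with mass $q_er^\gamma$.

A *configuration* is a finite family of disjoint tori, symmetric under $t\mapsto-t$, with one distinguished torus having $t=0$. Its measure is $\mu=\sum\mu_{\mathbb T}$, and its energy is
$$\mathcal E=\frac12\sum_{\mathbb T\neq\mathbb T'}\int\mathcal K\mu_{\mathbb T'}\,d\mu_{\mathbb T}.$$
We call it *balanced* if it is a nondegenerate critical point of $\mathcal E$ among symmetric choices of positions, with the distinguished torus kept fixed.

**Lemma 2.3.** *Given $\epsilon_1>0$, there is a compact family of balanced configurations for which the matrix $\int x\otimes x\,d\mu$ is within $\epsilon_1$ of $\kappa_1I$, and $\int d\mu$ takes every value in a neighborhood of $0$.*

**Proof.** The interaction of two tori depends on their positions only through $c$, the hyperbolic cosine of their distance. For different edges it equals $q_eq_{e'}K_\beta(c)$, where $\beta=\omega_e\cdot\omega_{e'}$ and

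$$K_\beta(c)=\frac1{2\pi}\int_0^{2\pi}(2c-2\beta\cos\theta)^{-\gamma}d\theta=\sum_{k\geqslant0}C_k\beta^{2k}c^{-\gamma-2k},\qquad C_k>0.$$

We start with a *core* of four tori at $o=(1,0)$, one of them distinguished. Their edges are $12,34,23,14$ and their charges are $2,4,-3,-3$. On $12$ and $34$ the squared weights $\omega_{e,i}^2$ are $1/2$. On $23$ and $14$ they are $1/3$ at the vertices $1,2$ and $2/3$ at the vertices $3,4$. Then $\sum q_e=0$. For $k\geqslant1$, the sum $\sum_eq_e\omega_{e,i}^{2k}$ equals

$$\alpha_k=2\cdot2^{-k}-3\cdot3^{-k}\quad(i=1,2),\qquad\alpha_k'=4\cdot2^{-k}-3(2/3)^k\quad(i=3,4).$$

Here $\alpha_1=\alpha_1'=0$, so the core has zero mass and zero second moments. For $k\geqslant2$ we have $\alpha_k>0>\alpha_k'$.

Adjacent edges have charges of opposite signs. Hence the Hessian of the core in the variables $l_e=\log r_e$ is

$$|K_0'(1)|\Big(\sum q_el_e\Big)^2+\sum_{\text{adjacent pairs}}|q_eq_{e'}|\,|K_\beta'(1)-K_0'(1)|\,(l_e-l_{e'})^2.$$

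It is positive definite once one $l_e$ is fixed. The interaction of the core with a torus of another edge $e$ is $q_eV_e(c)$, where

$$V_e(c)=\sum_{k\geqslant2}C_kc^{-\gamma-2k}\big[\alpha_k(\omega_{e,1}^{2k}+\omega_{e,2}^{2k})+\alpha'_k(\omega_{e,3}^{2k}+\omega_{e,4}^{2k})\big].$$

Give the edges $13$ and $24$ the squared weights $(\theta,1-\theta)$. For each $c>1$, monotonicity in $\theta$ gives a unique $\theta(c)\in(0,1)$, smooth in $c$, with $V_{13}'(c)=0$. If $V_{13}''(c)$ also vanished for every $c$, then $\theta(c)$ would be constant and $(\theta/(1-\theta))^k=-\alpha_k'/\alpha_k$ for all $k\geqslant2$. For $k=2,3$ the right side is $2$ and $14/5$, which is impossible. We can therefore fix $D>0$ and $\theta$ with $V'_{13}(\cosh D)=0\neq V''_{13}(\cosh D)$.

Now add the following tori, with charges $q_e=\delta p_e$, where $p_e\neq0$ and $\delta$ is small.

- One torus at $o$ for each edge $\{i,i'\}$ with $i\leqslant4<i'$. The squared weights are $(1/2,1/2)$, except for $(1/3,2/3)$ on $15$. For these edges $V_e'(1)\neq0$.
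- Two tori with edge $13$, at $(e^{\pm D_1},0)$.
- If $N$ is odd, two tori with edge $24$, at $(1/\cosh D_2,\pm\tanh D_2)$.

This configuration is invariant under inversion in the unit sphere. It is therefore critical as soon as the derivatives in $D_1,D_2$ vanish. After division by $\delta$, the Implicit Function Theorem solves these equations with $D_i=D+O(\delta)$.

To check nondegeneracy, split the variables into three groups: those of the core; the radial variables about $o$ of the added tori; and, for odd $N$, the polar angle $\psi$ about $o$ of the pair $24$. Tori located at $o$ interact with this pair independently of $\psi$. Multiply the three groups of rows and columns of the Hessian by $1,\delta^{-1/2},\delta^{-1}$. As $\delta\to0$, the result tends to

$$\begin{pmatrix}H_0&0&p_{24}\mathbf h\\0&H_1&0\\p_{24}\mathbf h^T&0&h_1p_{24}^2+h_2p_{13}p_{24}\end{pmatrix}.$$

Here $H_0,H_1$ are invertible and $\mathbf h,h_1,h_2$ do not depend on $(p_e)$. The number $h_2$ is a positive multiple of the second derivative at $\psi=\pi/2$ of $\sum_\pm K_0(\cosh^2D\pm\sinh^2D\cos\psi)$, so $h_2>0$. The limit is thus invertible unless $p_{13}/p_{24}$ takes one particular value. For even $N$ the last row and column are absent.

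The second moment matrix of $\mu$ is determined by the numbers $\int|z_i|^2d\mu$ and, for odd $N$, $\int x_N^2d\mu$. These numbers and the mass, divided by $\delta$, converge to a linear function of $(p_e)$. We claim that this function is onto. The vectors $(\omega_{e,i}^2)_i$ of the first family span $\mathbb R^n$: the edges other than $15$ form a connected bipartite graph and span a hyperplane, which does not contain the vector of $15$. For this family the mass equals $\int|x|^2d\mu$. For the pair $13$ these two quantities are in the ratio $\cosh\gamma D:\cosh(\gamma+2)D$. Only the pair $24$ contributes to $\int x_N^2d\mu$. This proves the claim.

Choose $(p_e)$ with limiting mass $0$ and limiting second moments $\kappa_1I$. All coefficients of the mass functional are positive. Hence a small perturbation within its kernel makes every $p_e$ nonzero and avoids the exceptional ratio. Let one $p_e$ vary in a small closed interval, fix $\delta$ small, and divide all charges by $\delta$. This gives the family. □

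The next lemma makes different lattices compatible with a single group. We let $(\mathbb R/2\pi\mathbb Z)^n$ act by rotating the coordinates $z_i$.

**Lemma 2.4.** *Let a matrix in $GL_2(\mathbb R)$ be given for each edge $e$. There exist matrices $B_e'$ arbitrarily close to them with the following property. For arbitrarily small $\ell>0$, some finite subgroup $G\subset(\mathbb R/2\pi\mathbb Z)^n$ projects onto $2\ell B_e'\mathbb Z^2/2\pi\mathbb Z^2$ in the coordinates of each $e$, and contains a nontrivial rotation of each single coordinate.*

**Proof.** Approximate the given matrices by $C_e/k$, where $k\in\mathbb N$ and the $C_e$ are invertible integer matrices with nonzero entries and pairwise disjoint spectra. The polynomials $\det(I+tC_e)$ are pairwise coprime. Let $t$ be a large common multiple of their resultants and of all the entries. Set $A_e=I+tC_e$, $d_e=\det A_e$ and $B_e'=A_e/(tk)$. Since $A_e\equiv I\pmod t$, the $d_e$ are pairwise coprime and each row of $A_e$ has coprime entries.

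Let $\Gamma=\{g\in\mathbb Z^n:\ g|_e\in A_e\mathbb Z^2\text{ for all }e\}$. We claim that $\Gamma$ projects onto $A_e\mathbb Z^2$. Prescribe $g|_e\in A_e\mathbb Z^2$. Any other edge $e'$ shares at most one index with $e$, so its condition can be met, by the property of the rows. That condition only depends on $g$ modulo $d_{e'}$. The Chinese Remainder Theorem proves the claim.

Let $K$ be a large multiple of $\prod d_e$, and take $G=(2\pi/K)\Gamma/2\pi\mathbb Z^n$ and $\ell=\pi tk/K$. The last assertion holds because $\Gamma\supset(\prod d_e)\mathbb Z^n$. □

We finish with the linear theory for one bubble. Let $U_j=U_{\xi_j,\lambda_j}$, where $\lambda_j$ is comparable to a small number $\lambda$. Put $d_j=|y-\xi_j|$, $\chi_j=\chi((y-\xi_j)/\lambda_j)$ and

$$Z_{j0}=\lambda_j\partial_{\lambda_j}U_j,\qquad(Z_{j1},\dots,Z_{jN})=\lambda_j\nabla_{\xi_j}U_j,\qquad w_j=\frac{\lambda^{\gamma+4}}{(\lambda+d_j)^{2m+2}(1+d_j)^s}.$$

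We shall often use

$$|Z_{jk}|\leqslant CU_j,\qquad U_j^{p-1}\leqslant C\lambda^4(\lambda+d_j)^{-2m-4}. \tag{2.6}$$

**Lemma 2.5.** *For $g\in L^\infty(\mathbb R^N)$ set $c_{jk}=\int gw_jZ_{jk}\big/\int\chi_jZ_{jk}^2$. There is a unique $\phi_j$, orthogonal to all $U_j^{p-1}Z_{jk}$ and $O(d_j^{-2})$ at infinity, such that*

$$\phi_j=\mathcal K\varpi_j,\qquad\varpi_j=pU_j^{p-1}\phi_j+gw_j-\sum_kc_{jk}\chi_jZ_{jk}.$$

*Moreover, $|\varpi_j|\leqslant C\|g\|_\infty w_j$ and $|\phi_j|\leqslant C\|g\|_\infty\lambda^{\gamma+4}(\lambda+d_j)^{-2}(1+d_j)^{2-s}$.*

**Proof.** Rescale to $U=U_{0,1}$. The operator $\phi\mapsto\mathcal K(pU^{p-1}\phi)$ is compact on the continuous functions with norm $\sup(1+|y|)^2|\phi|$. By iteration its fixed points are $O(|y|^{-s})$, so they have finite energy. By the nondegeneracy theorem of [3], the finite energy solutions of the linearized equation are the combinations of the $Z_k$.

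Since $\int pU^{p-1}Z_k\,\mathcal K\psi=\int Z_k\psi$, the Fredholm alternative gives existence, uniqueness and $|\phi_j|\leqslant C\|g\|_\infty\lambda^{\gamma+4}(\lambda+d_j)^{-2}$. Suppose that this bound holds with an extra factor $(1+d_j)^{-a}$. By (2.6) and the equation, it then holds with $a$ replaced by $\min\{a+3,s-2\}$. Finitely many steps give both estimates. □

## 3. Concentration along the tori

Fix $\epsilon>0$. Choose a neighborhood $\mathcal U$ of $(h_0,0)$, as in Lemma 2.1, on which $\|\eta\|_{C^2}<\epsilon$ and $\|v\|_{C^1}$ is bounded.

For small $\rho>0$, Lemma 2.3 gives a balanced configuration of mass $\rho^2$, with positions $Y^*$. Allow positions $Y$ with $|Y-Y^*|\leqslant\rho^3$. Push the measure forward by $x\mapsto\rho x$ and multiply it by $\rho^{-2}$. From now on $\mathbb T,r,t,q_e$ and $\mu_{\mathbb T}$ refer to the resulting configuration, whose measure we call $\mu_Y$.

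This measure is even, has mass $1+O(\rho)$ and total variation $O(\rho^{-2})$, and is supported in $B_{C\rho}$. Taylor's formula and (2.3) give
$$\|\mathcal K\mu_Y-h_0\|_{\mathcal H}\leqslant C\epsilon_1+O(\rho).$$
We fix $\epsilon_1$ so that, for small $\rho$, all the points $(\mathcal K\mu_Y,0)$ lie in a closed ball inside $\mathcal U$.

Let $\mathcal F(Y)$ list the derivatives of the original energy along $r\partial_r+t\partial_t$ and, if $t\neq0$, along $\partial_t$. The list runs over the non-distinguished tori, with one from each mirror pair. Then $Y^*$ is a nondegenerate zero of $\mathcal F$, uniformly in $\rho$. We fix $\rho$ small. Its size is determined by the above and by the term $O(\rho^{s+2})$ in Lemma 3.2, whose constant is independent of $\rho$. All other constants below may depend on $\rho$.

For $b\in\mathbb R^3$, with powers taken componentwise, set

$$\mathbf n(b)=\gamma\tilde M\big(|b|^{2/\gamma}b\big)+(\gamma+2)|b|^{2/\gamma}\tilde Mb.$$

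Then $b^*\cdot\mathbf n(b^*)=(2\gamma+2)c_*\neq0$. Put $T_1=b^*\cdot\mathbf n(b^*)/(b^*\cdot M_Tb^*)$. For $\tau>0$ and $b^\perp\perp b^*$ define

$$\mathcal A(\tau,b^\perp)=Mb^\perp+\tau T_1M_Tb^*-\tau^{1+2/\gamma}\mathbf n(b^*).$$

By Lemma 2.2, $\mathcal A$ has a nondegenerate zero $(1,b_*^\perp)$. For $e=\{i,i'\}$, define $L_e>0$ by

$$\pi^2\omega_{e,i}\omega_{e,i'}T_*^{-1/2}(1-\beta_1-\beta_2)L_e^{\gamma-2}=|q_e|. \tag{3.1}$$

Let $\lambda>0$ be small and $T=T_*+T_1\lambda^2$. Apply Lemma 2.4 with $B_e'$ within $\lambda^3$ of $L_e\,\mathrm{diag}(\omega_{e,i},\omega_{e,i'})^{-1}B_T$. We choose $\ell\leqslant\lambda^4$ last, so small that the finitely many errors below which tend to zero with $\ell$, for fixed $\lambda$, are absorbed in the stated remainders. The symbol $o(1)$ refers to $\lambda\to0$ and is uniform in all unknowns.

Besides its position, each torus has parameters $\tau,b^\perp,\sigma,\nu_1,\nu_2$. Here $\nu_a\in\mathbb R^2$ if $t=0$, $\nu_a\in\mathbb R^3$ if $t\neq0$, and $\nu_3=0$. Mirror tori have mirror parameters. We require

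$$|Y-Y^*|\leqslant\rho^3,\qquad|(\tau,b^\perp)-(1,b_*^\perp)|\leqslant\lambda^{1/2},\qquad|\sigma|,|\nu|\leqslant\lambda^{3/2}, \tag{3.2}$$

and write $b=\tau b^*+\lambda^2b^\perp$ and $L=rL_e$.

We work in the variable $y=x/\ell$. For each torus and each $k\equiv\mathbf k_a\pmod2$, let $\theta=\ell B_e'k$. We place a center *of class $a$* at the point with coordinates

$$z_i=\Big(\frac{r\omega_{e,i}e^\sigma}\ell+L\nu_{a,1}\Big)e^{\mathrm i\theta_1},\qquad z_{i'}=\Big(\frac{r\omega_{e,i'}e^{-\sigma}}\ell+L\nu_{a,2}\Big)e^{\mathrm i\theta_2},$$

and $y_N=t/\ell+L\nu_{a,3}$ if $t\neq0$. The other coordinates are zero. Each class on each torus has $n_e=\pi^2/(\ell^2|\det B_e'|)$ distinct points. Enumerate all centers as $\xi_j$. A center of class $a$ receives the scale $\lambda_j=L\lambda|b_a|^{1/\gamma}$ and the sign $\iota_j=\operatorname{sgn}(q_eb_a)$.

This arrangement is invariant under the group $\mathcal G$ generated by $G$, complex conjugation and, for odd $N$, the reflection in $y_N$. The group $G$ is transitive on each class of each torus. Let $\mathcal V_j$ be spanned by the radial directions of $z_i,z_{i'}$ at $\xi_j$ and, if $t\neq0$, by the $y_N$ direction. Every vector fixed by the stabilizer of $\xi_j$ lies in $\mathcal V_j$. Indeed, the stabilizer contains rotations of the other complex coordinates, conjugation followed by a rotation through $2\theta$, and the reflection if $t=0$.

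The balls $\mathbb B_j=B_{c_0}(\xi_j)$ are disjoint for some fixed $c_0>0$. A ball of radius $R\geqslant1$ contains at most $CR^2$ centers. It contains at least $cR^2$ if it is centered at one of them and $R\leqslant 2/\ell$. Put $d=\min_j d_j$ and $w=\sum_j w_j$. For $|y|\leqslant1/(2\ell)$ we obtain

$$\sum_j(1+d_j)^{-s}\leqslant C(1+d)^{2-s},\qquad w\geqslant c\lambda^{\gamma+4}(1+d)^{-N}. \tag{3.3}$$

The last unknown is a $\mathcal G$-invariant function $g$ with $\|g\|_\infty\leqslant A$, where $A$ is fixed in Lemma 3.1. With the notation of Lemma 2.5, define

$$\varrho=\sum_j(\iota_jU_j^p+\varpi_j),\qquad\Lambda=\lambda^\gamma\ell^{s-2},\qquad\hat\varrho(x)=\Lambda^{-1}\ell^{-2m}\varrho(x/\ell).$$

By (3.1) and Lemma 2.5, $\hat\varrho$ is bounded in $L^1$, $\hat\varrho-\mu_Y\to0$ weakly as measures, and $\hat\varrho\to0$ uniformly away from the tori. Hence

$$h:=\mathcal K(\chi\hat\varrho)=\mathcal K\mu_Y+o(1)\ \text{ in }\mathcal H,\qquad\delta:=\kappa\ell^{-2m}\Lambda^{p-1}=o(1).$$

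So $(h,\delta)\in\mathcal U$, and Lemma 2.1 provides $\eta$ and $v$. Let $\hat u=h+v$ in $B_{3/5}$, extended to $\Omega_{1+\eta}$ by that lemma, and set $u(y)=\Lambda\hat u(\ell y)$. For $|y|\leqslant1/(2\ell)$,

$$u=\sum_j(\iota_jU_j+\phi_j)+O(\Lambda). \tag{3.4}$$

Define $g'=0$ outside this ball and, inside it,

$$g'w=f(u)-\sum_j\big(\iota_jU_j^p+pU_j^{p-1}\phi_j\big). \tag{3.5}$$

The function $g'$ is $\mathcal G$-invariant. Put $J_{jk}=\int g'w_jZ_{jk}$. By symmetry, the vector $J_j=(J_{j1},\dots,J_{jN})$ belongs to $\mathcal V_j$.

**Lemma 3.1.** *There exists $A$ such that $\|g'\|_\infty\leqslant A$ for all small $\lambda$. If $\xi_j$ has class $a$, then*

$$J_{j0}=\pm\gamma|b_a|\lambda^{s+2}\big(\mathcal A_a(\tau,b^\perp)+O(\lambda)\big),$$

*and, for $a=1,2$,*

$$J_j=\mp s|b_a|^{1+1/\gamma}\lambda^{s+1}\big(\mathcal B_a(\nu)+O(\lambda^2)\big).$$

*Here $\pm$ is the sign of $q_e$, and $\mathcal B$ acts on each component of $\nu$.*

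**Proof.** Let $H_j=\sum_{l\neq j}\iota_lU_l$. Its derivatives are $O(\lambda^\gamma)$ in $\mathbb B_j$. As $\ell\to0$, the centers seen from $\xi_j$ converge to three parallel planar lattices. Their squared distances to $\xi_j$ are $L^2(Q(k)+|\nu_a-\nu_{a'}|^2)(1+O(\lambda^3))$. The tails of the lattice sums are uniformly small, by the bound on the number of centers. Using (2.1), (3.2) and the evenness of $M$ in $\sigma$, we find

$$\begin{aligned}H_j(\xi_j)&=\pm(\lambda/L)^\gamma\big[M(T,0)b-\gamma\lambda^2\tilde M(|b|^{2/\gamma}b)+O(\lambda^3)\big]_a,\\ \lambda_j^2\Delta H_j(\xi_j)&=\pm(\lambda/L)^\gamma\big[-4\gamma(m-1)\lambda^2|b|^{2/\gamma}\tilde Mb+O(\lambda^3)\big]_a,\\ L\nabla H_j(\xi_j)&=\mp s(\lambda/L)^\gamma\Big[\sum_{a'}b^*_{a'}\tilde M_{aa'}(\nu_a-\nu_{a'})+O(\lambda^2)\Big].\end{aligned}\tag{3.6}$$

In particular, $|H_j|\leqslant C\lambda^\gamma(\lambda+d_j)^2$ in $\mathbb B_j$.

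By (3.3) and (3.4), in $\mathbb B_j$ we have $u=\iota_jU_j+\phi_j+H_j+R_j$, with $|R_j|\leqslant CA\lambda^{\gamma+4}$. Thus $|u-\iota_jU_j|\leqslant C\lambda^\gamma\leqslant CU_j$ for small $\lambda$, and

$$f(u)-\iota_jU_j^p-pU_j^{p-1}\phi_j=pU_j^{p-1}(H_j+R_j)+O\big(U_j^{p-2}(u-\iota_jU_j)^2\big). \tag{3.7}$$

Use (2.6), Lemma 2.5 and $U_j^{-1}\leqslant C\lambda^{-\gamma}(\lambda+d_j)^s$. They bound the right side by $(C+o(1))w_j$, with $C$ independent of $A$. Outside $\mathbb B_l$, the $l$-th term of the sum in (3.5) is at most $(C+o(1))w_l$. Outside all the balls, (3.3) gives
$$|f(u)|\leqslant C\lambda^{\gamma+2m}(1+d)^{-(s-2)p}\leqslant Cw,$$
because $(s-2)p\geqslant s-2+3m\geqslant N$. Therefore $\|g'\|_\infty\leqslant C+o(1)$, and we take $A=C+1$.

We now compute $J_{jk}$. The integral outside $\mathbb B_j$ is $O(\lambda^{s+4})$. Inside $\mathbb B_j$, the function $g'w_j$ differs from (3.7) by $O(\lambda^{\gamma+4})$. Moreover, $\int_{\mathbb B_j}(U_j+U_j^p)=O(\lambda^\gamma)$ and $\int_{\mathbb B_j}U_j^{p-1}=O(\lambda^4)$. Hence

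$$J_{jk}=\int_{\mathbb B_j}pU_j^{p-1}Z_{jk}H_j+O(\lambda^{s+4}).$$

Replace $H_j$ by its quadratic Taylor polynomial and integrate over $\mathbb R^N$. The error is $O(\lambda^{s+3})$. Differentiating (2.2), we obtain

$$J_{j0}=\lambda_j^\gamma\Big(\gamma H_j+\frac{\gamma+2}{4(m-1)}\lambda_j^2\Delta H_j\Big)(\xi_j)+O(\lambda^{s+3}),$$

$$J_j=\lambda_j^{\gamma+1}\nabla H_j(\xi_j)+O(\lambda^{s+3}).$$

The lemma follows from (3.6). □

The forces which determine $\sigma$ and $Y$ are smaller than the errors in Lemma 3.1. We find them from identities of Pohozaev type. Choose cut-offs $\psi_{\mathbb T}$ with disjoint supports in $B_{1/4}$, equal to $1$ near all allowed positions of $\mathbb T$, and respecting the symmetries. Consider the vector fields

$$X_0=y,\qquad X_1=(z_i,-z_{i'}),\qquad X_2=\rho\ell^{-1}e_N,$$

where $X_1$ has no other components and $X_2$ is used only if $t\neq0$. Set

$$\mathcal X_ku=X_k\cdot\nabla u+\frac\gamma N(\operatorname{div}X_k)u,\qquad P_{\mathbb T,k}=\int\psi_{\mathbb T}(\ell y)\big(\varrho-f(u)\big)\mathcal X_ku\,dy.$$

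**Lemma 3.2.** *For every torus,*

$$P_{\mathbb T,1}=\tfrac12n_e\lambda^s\big(\sigma\,b^*\cdot M_{\sigma\sigma}b^*+O(\lambda^2)\big).$$

*The list of the numbers $P_{\mathbb T,0},P_{\mathbb T,2}$, arranged as in $\mathcal F$, equals*

$$\lambda^s\ell^{s-4}\rho^{-s-4}\big(\mathcal F(Y)+O(\rho^{s+2})+o(1)\big).$$

**Proof.** Since $(p+1)\gamma=N$, an integration by parts moves the term containing $f(u)$ to the support of $\nabla\psi_{\mathbb T}$, where $u=O(\Lambda)$. This term is therefore $O(\delta\lambda^s\ell^{s-4})$.

Write $\varrho_0=\psi_{\mathbb T}(\ell y)\varrho$ and $u=\mathcal K\varrho_0+u_1$. In $C^1(\operatorname{supp}\psi_{\mathbb T})$ we have
$$\Lambda^{-1}u_1(x/\ell)=\mathcal K(\mu_Y-\mu_{\mathbb T})+v+o(1).$$
Hence $u_1$ contributes $O(\lambda^s\ell^{s-4})$ to $P_{\mathbb T,1}$. To $P_{\mathbb T,0}$ it contributes

$$\lambda^s\ell^{s-4}\Big(\int(x\cdot\nabla+\gamma)\big(\mathcal K(\mu_Y-\mu_{\mathbb T})+v\big)\,d\mu_{\mathbb T}+o(1)\Big),$$

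and the same holds for $P_{\mathbb T,2}$ with the operator $\rho\partial_N$. The potential gives $\rho^{-s-4}\mathcal F(Y)$. The function $v$ gives $O(\rho^{-2})$, with a constant independent of $\rho$.

Symmetrizing the double integral shows that $\int\varrho_0\mathcal X_k\mathcal K\varrho_0=0$ for $k=0,2$. This proves the second assertion. For $k=1$ it gives

$$\frac12\iint\varrho_0(y)\varrho_0(y')\Theta(y-y')\,dy\,dy',\qquad\Theta(y)=-s\,\frac{|z_i|^2-|z_{i'}|^2}{|y|^{s+2}}.$$

We have $\varrho_0=\sum\iota_jU_j^p+O(\sum w_j)$, with sums over the centers of $\mathbb T$. Since
$$\int(U_j+\mathcal Kw_j)w_l\leqslant C\lambda^{s+2}(1+|\xi_j-\xi_l|)^{-s},$$
the remainder contributes $O(n_e\lambda^{s+2})$.

The interaction of $U_j^p$ with itself is zero, because $\Theta$ has zero spherical means. For $j\neq l$, Taylor's formula shows that the interaction of $U_j^p$ and $U_l^p$ is
$$(\lambda_j\lambda_l)^\gamma\Theta(\xi_j-\xi_l)+O\big(\lambda^{s+2}|\xi_j-\xi_l|^{-s-2}\big).$$
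In the planar limit, $L^s\Theta(\xi_j-\xi_l)=\partial_\sigma Q^{-\gamma}+O(\lambda^3Q^{-\gamma})$. The sum is therefore $\frac12n_e\lambda^s\big(b\cdot M_\sigma(T,\sigma)b+O(\lambda^2)\big)$, and (3.2) completes the proof. □

We can now prove Theorem 1.1. Divide the quantities in Lemmas 3.1 and 3.2 by their displayed nonzero factors. They become

$$\mathcal A+O(\lambda),\qquad\mathcal B(\nu)+O(\lambda^2),\qquad\sigma\,b^*\cdot M_{\sigma\sigma}b^*+O(\lambda^2),\qquad\mathcal F+O(\rho^{s+2})+o(1). \tag{3.8}$$

Each leading term has a nondegenerate zero at the center of the corresponding ball in (3.2). Apply the inverse of its derivative at that zero to the corresponding quantity in (3.8), and subtract the result from the parameter. The new parameters lie at distances $O(\lambda)$, $O(\lambda^2)$, $O(\lambda^2)$ and $O(\rho^6)+o(1)$ from the centers. So they satisfy (3.2).

Together with $g\mapsto g'$, this defines a self-map of a convex set, which is compact and metrizable when $g$ has the weak-$*$ topology. The map is continuous for fixed $\lambda$ and $\ell$. Indeed, convergence of the unknowns implies weak-$*$ convergence of $\varrho$, and local $C^1$ convergence of $\phi_j$, $h$ and $v$. The Schauder–Tychonoff theorem gives a fixed point. At this point $g=g'$ and all quantities in (3.8) vanish.

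By (3.5),
$$\varrho-f(u)=-\sum_{j,k}c_{jk}\chi_jZ_{jk}\qquad\text{for }|y|\leqslant1/(2\ell).$$
By Lemma 2.1, $\hat u$ solves $(-\Delta)^m\hat u=\delta f(\hat u)$ in $\Omega_{1+\eta}$, up to the rescaling of this smooth, compactly supported error. Since $\hat u$ has no zeros near $\{1/4\leqslant|x|\leqslant1/2\}$, it is smooth there, and so $h\in C^\infty(\Sigma)$. Thus $\eta$ is smooth, $\hat u\in C^{2m}(\overline\Omega_{1+\eta})$, and $\hat u$ vanishes to order $m+1$ on the boundary.

It remains to remove the multipliers. By construction, $c_{j0}=0$ for all $j$, and $c_j=(c_{j1},\dots,c_{jN})\in\mathcal V_j$ vanishes for the classes 1 and 2. On a given torus, all centers of class 3 contribute equally to $P_{\mathbb T,k}$. On the support of $\chi_j$ we have $u=\iota_jU_j(1+o(1))$. After an integration by parts, $P_{\mathbb T,k}=0$ therefore gives

$$c_j\cdot\big(\ell X_k(\xi_j)+o(1)\big)=0.$$

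The vectors $\ell X_k(\xi_j)$ form a basis of $\mathcal V_j$, uniformly as $\lambda\to0$. Hence all multipliers vanish on the non-distinguished tori.

For the distinguished torus, $P_{\mathbb T,0}$ is now a multiple of

$$\int_{\Omega_{1+\eta}}\big((-\Delta)^m\hat u-\delta f(\hat u)\big)(x\cdot\nabla\hat u+\gamma\hat u)\,dx.$$

The extension of $\hat u$ by zero belongs to $H^{m+1}(\mathbb R^N)$. So this integral is the derivative of the energy along the dilations $t^\gamma\hat u(tx)$, and it vanishes by scale invariance. Together with $P_{\mathbb T,1}=0$, this removes the last multipliers.

Therefore $\delta^{1/(p-1)}\hat u$ solves (1.2) in $\Omega_{1+\eta}$. It changes sign, since it contains bubbles of both signs. Theorem 1.1 is proved. □

## 4. Generic nonexistence

In this section $N>2m$ is arbitrary. For $K\in\mathbb N$, let $\mathcal D_K$ be the set of $R\in\mathcal D$ for which (1.2) has a solution in $\Omega_R$ with $0<\|u\|_\infty\leqslant K$. For such a solution, $\|u\|_\infty^{p-1}$ is at least the first Dirichlet eigenvalue of $(-\Delta)^m$. The estimates of [1] then show that $\mathcal D_K$ is closed. By Baire's theorem, Theorem 1.2 follows from the next lemma.

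**Lemma 4.1.** *The set $\mathcal D_K$ has empty interior.*

**Proof.** Fix $R_0\in\mathcal D$ and an open ball $B$ containing $\overline\Omega_{R_0}$. Let $u$ be a solution with $\|u\|_\infty\leqslant K$ in a subdomain of $B$. The Dirichlet kernel of $(-\Delta)^m-f'(u)$ is a subspace of $H_0^m(B)$ on which the Rayleigh quotient is at most $pK^{p-1}$. Its dimension is thus bounded by a number $k$ depending only on $K$ and $B$.

Choose nonzero smooth functions $\psi_0,\dots,\psi_k\geqslant0$ on $S^{N-1}$ with disjoint supports. For small $t\in\mathbb R^{k+1}$ put $R_t=R_0+\sum t_i\psi_i$. Let $\Phi_t:\overline\Omega_{R_0}\to\overline\Omega_{R_t}$ be diffeomorphisms which preserve rays and depend smoothly on $t$. Let $\mathcal S\subset\mathbb R^{k+1}\times C^{2m}(\overline\Omega_{R_0})$ be the set of pairs $(t,u\circ\Phi_t)$, where $u$ solves (1.2) in $\Omega_{R_t}$ and $0<\|u\|_\infty\leqslant K$. It suffices to show that the projection of $\mathcal S$ to $\mathbb R^{k+1}$ has measure zero.

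Let $\Gamma_i$ be the part of the boundary lying over $\{\psi_i>0\}$, and let $j_i$ be the least $j$ with $\partial_r^ju\not\equiv0$ on $\Gamma_i$. By (1.3), $u$ vanishes to order $m+1$ on the whole boundary, so $j_i\geqslant m+1$. Also $j_i\leqslant2m-1$. Otherwise the extension of $u$ by zero across $\Gamma_i$ would satisfy $|\Delta^mu|\leqslant C|u|$ and vanish on an open set, which forces $u\equiv0$ by [19]. The values of $(j_0,\dots,j_k)$ divide $\mathcal S$ into finitely many strata.

Fix a point of a stratum, with parameter $t^*$ and solution $u^*$. To a pair $(\dot t,\phi)\in\mathbb R^{k+1}\times C^{2m}(\overline\Omega_{R_0})$ associate

$$W=(\dot t\cdot\partial_t\Phi_{t^*})\circ\Phi_{t^*}^{-1},\qquad\dot u=\phi\circ\Phi_{t^*}^{-1}-W\cdot\nabla u^*.$$

Let $\pi(\dot t,\phi)$ be the $L^2$ projection of $\dot u$ onto the Dirichlet kernel of $(-\Delta)^m-f'(u^*)$. We claim that

$$\|\zeta-\zeta'\|\leqslant C\|\pi(\zeta-\zeta')\| \tag{4.1}$$

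for all $\zeta,\zeta'$ in the stratum close to the chosen point.

Suppose that the claim is false. Take pairs converging to that point for which (4.1) fails with constants tending to infinity, and normalize their differences. Subtracting the equations and using the Hölder continuity of $f'$, we see from [1] that the normalized differences are bounded in $C^{2m,\alpha}$ for some $\alpha>0$. A subsequence converges to a pair $(\dot t,\phi)$ of norm one with $\pi(\dot t,\phi)=0$.

The corresponding $\dot u$ solves the linearized equation. Both $\phi$ and $W\cdot\nabla u^*$ vanish to order $m$ on the boundary. Hence $\dot u$ lies in the Dirichlet kernel, and so $\dot u=0$.

Since the pairs belong to one stratum, $\phi$ vanishes to order $j_i$ on $\Gamma_i$. The same is then true of $W\cdot\nabla u^*$. Taking $j_i-1$ radial derivatives gives $\dot t_i\psi_i\,\partial_r^{j_i}u^*=0$ on $\Gamma_i$, so $\dot t_i=0$ for every $i$. Therefore $W=0$ and $\phi=0$, a contradiction. This proves (4.1).

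By (4.1) and separability, $\mathcal S$ is a countable union of Lipschitz images of subsets of $\mathbb R^k$. Its projection to $\mathbb R^{k+1}$ has measure zero, which proves the lemma and Theorem 1.2. □
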